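\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newcommand{\hd}[1]{\par\medskip\noindent{\bf #1}\quad}
\newcommand{\pf}{\par\smallskip\noindent{\it Proof}\quad}
\newcommand{\eop}{\hfill$\Box$\par\medskip}
\newcommand{\T}{\mathbb T^3}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\cD}{\mathcal D}
\newcommand{\bE}{\mathbf E}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title{\bf The reflected stochastic quantization equation in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We solve the dynamical $\Phi^4_3$ equation on the torus with normal reflection on an arbitrary closed convex set $\Gamma\subset H^{-s}$, $s>1/2$, with nonempty interior. No regularity of the boundary is assumed. The solution is global, probabilistically strong and pathwise unique. It is the limit of the regularized reflected equations with the usual counterterms, and it is a Markov process which is reversible for the $\Phi^4_3$ measure conditioned on $\Gamma$. The proof rests on a monotonicity property of the renormalized drift that holds up to a logarithmic loss.
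\end{abstract}

\noindent{\footnotesize{\bf 2020 Mathematics Subject Classification}: 60H17, 60H15, 60J55, 81S20}

\noindent{\footnotesize{\bf Keywords}: Stochastic reflection problems, Stochastic quantization, $\Phi^4_3$ model, Skorohod problem, Pathwise uniqueness, Gelfand triples}

\section{Introduction}
Reflection problems driven by space-time white noise go back to Nualart and Pardoux [NP92]. Their connection with integration by parts on infinite dimensional convex sets was developed in [Za02], [BDT09] and [RZZ12]. In [RZZ15] R\"ockner, Zhu and Zhu introduced BV functions for differentiable measures and used them to construct martingale solutions of the reflected $P(\phi)_2$ stochastic quantization equation on regular convex sets. Their construction needs the logarithmic derivative of the field measure, which for a quartic interaction contains the Wick cube of the field. In three dimensions the Wick cube does not exist at a fixed time.

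In this paper we solve the three dimensional problem. Formally it is the inclusion
\begin{equation}\label{main}
dX+\big((1-\Delta)X+X^3-\infty\cdot X+N_\Gamma(X)\big)dt\ni\sqrt2\,dW,\qquad X(0)=x\in\Gamma,
\end{equation}
on the torus $\T$. Here $W$ is a cylindrical Wiener process in $H=L^2(\T)$, the set $\Gamma$ is closed and convex with nonempty interior in $E=H^{-s}$ for some $s>1/2$, and
$$N_\Gamma(x)=\{l\in E^*:\la l,y-x\ra\le0\ \text{ for all }y\in\Gamma\}.$$
We prove the following (Theorems 4.3 and 4.4).
\begin{itemize}
\item For every initial point in $\Gamma$ with the regularity of the field, (\ref{main}) has a pathwise unique global strong solution. The reflection term is continuous and of bounded variation in $E^*$.
\item The reflected equations with regularized noise converge to this solution in probability. The reflection requires no new counterterm.
\item The solution is a Markov process, reversible for the $\Phi^4_3$ measure conditioned on $\Gamma$.
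\end{itemize}
The boundary of $\Gamma$ may have infinitely many faces and corners. We treat neither infinite volume nor sets with empty interior.

The main difficulty is uniqueness. For a general convex set, the available information on the difference of two reflection terms is the monotonicity of $N_\Gamma$ in the scalar product of $H$. One would like to combine it with a one-sided Lipschitz bound for the drift in $H$, but such a bound is not to be expected for $\Phi^4_3$ (Remark 4.5). The equation becomes classical after multiplication by a rough factor $e^\Theta$. This, however, makes the reflection oblique, with a direction that is rough in time. For rough differential equations, reflection on a convex set can destroy uniqueness [Ga21].

We estimate the transformed equation with the weight $e^{-2\Theta_\ell}$, where $\Theta_\ell$ is $\Theta$ smoothed at scale $\ell$. The reflection and the small scales then contribute an error $\ell^{\delta}$ for some $\delta>0$. A bound on the operator norms of second chaos kernels shows that the remaining scales produce a growth rate of order $\log(1/\ell)$ only. The distance between two solutions at time $t$ is therefore of order $\ell^{\delta-Ct}$, which tends to zero with $\ell$ when $t$ is small. The same weighted inequality, with $\ell$ chosen according to the size of the solution, gives global existence.

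Without reflection, (\ref{main}) was solved locally in [Ha14] and [CC18] and globally in [MW17], and its Dirichlet form was studied in [ZZ18]. We use these results as input. Reflection for log-concave reference measures is covered by [ASZ09]. Recent work treats reflected evolution equations with function-valued solutions [BZ23], [LLZ26] and Skorohod problems for heat equations in one space dimension [GR26]. We know of no earlier existence or uniqueness result for (\ref{main}).

Several ideas below are borrowed. The exponential transformation is due to Jagannath and Perkowski [JP23]. Bounding the variation of the reflection term by means of an interior ball goes back to [Ta79] and [Ce98]. The passage from a logarithmic loss to uniqueness is that of Yudovich [Yu63]. The $\Phi^4_3$ dynamics tilted by a cylinder function was used in [HSt22].

In Section 2 we formulate a deterministic Skorohod problem, and in Section 3 we solve it. Section 4 contains the stochastic estimate, the main theorems and examples. The facts we need about the equation without reflection are stated in the Appendix.

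\section{The transformed equation and the associated Skorohod problem}
Let $\T=(\mathbb R/\mathbb Z)^3$. We write $\|\cdot\|$ for the norm of $H$, and $\la\cdot,\cdot\ra$ for its scalar product and the dualities extending it. $H^r$ is the Sobolev space with norm $\|(1-\Delta)^{r/2}\cdot\|$, and $\cC^r$ is the closure of $C^\infty(\T)$ in $B^r_{\infty,\infty}$. We refer to [BCD11] for the standard properties of these spaces. In particular, $\cC^a$ acts continuously by multiplication on $\cC^b$ and on $H^b$ if $|b|<a$.

Fix $s>1/2$ and the Gelfand triple $E^*=H^s\subset H\subset E=H^{-s}$. Set
$$\sigma=\tfrac1{50},\qquad \beta=\tfrac12+\sigma,\qquad\kappa=\tfrac{\sigma}{64},$$
and fix $\alpha$ with $\frac12<\alpha<\min(s,\beta)$, so that $\cC^{-\alpha}\subset E$. We assume throughout:

\hd{Hypothesis 2.1} $\Gamma\subset E$ is closed and convex, and has nonempty interior.
\medskip

We fix a smooth $x_0$ and $\varrho>0$ such that $\Gamma$ contains the closed ball in $E$ with centre $x_0$ and radius $4\varrho$.

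Write $\Gamma=\bigcap_{j\ge1}\{\la l_j,\cdot\ra\le c_j\}$ with $l_j\in E^*$. Choose trigonometric polynomials $l_{j,n}$ with $\|l_{j,n}-l_j\|_{E^*}\le n^{-2}$. Let $\theta\geq0$ be a smooth convex function which vanishes exactly on $(-\infty,0]$ and is affine near $+\infty$. For integers $n\ge\|x_0\|_E+4\varrho$ put
$$U_n(x)=n\sum_{j\le n}\theta\big(\la l_{j,n},x\ra-c_j-1/n\big),$$
and denote its $H$-gradient by $DU_n$. Let $U_\infty$ be $0$ on $\Gamma$ and $+\infty$ elsewhere. These functions are convex, and
\begin{equation}\label{U}
U_n=0\ \text{ on }\Gamma\cap\{\|\cdot\|_E\le n\},\qquad U_n(x_n)\to\infty\ \text{ if }x_n\to x\notin\Gamma .
\end{equation}

Fix $T>0$. A \emph{datum} is an element $\mathbf d=(\Phi,\Theta,B)$ of the Banach space
$$\cD=C([0,T];\cC^{-\alpha})\times\big(C([0,T];\cC^{1-\kappa})\cap C^1([0,T];\cC^{-1-\kappa})\big)\times L^{3/2}(0,T;\cC^{-\alpha}).$$
Smooth data are dense in $\cD$. Given $\mathbf d$, we set $A=-3e^{-\Theta}\Phi\in C([0,T];\cC^{-\alpha})$ and
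\begin{equation}\label{N}
\cN(w)=\Delta w-2\nabla\Theta\cdot\nabla w-e^{-2\Theta}w^3+Aw^2+Bw .
\end{equation}
In Section 4, $\Phi$ will be the solution without reflection and $\Phi+e^{-\Theta}w$ the reflected one. The products in (\ref{N}) are defined by duality, through the following estimates.

\hd{Lemma 2.2} For $0<a<b<1$,
\begin{equation}\label{p1}
|\la g,f_1f_2\ra|\lesssim\|g\|_{\cC^{-a}}\big(\|f_1\|_{H^b}\|f_2\|+\|f_1\|\|f_2\|_{H^b}\big).
\end{equation}
For $f=w$ or $f=(-\Delta)^\sigma w$, and every $\delta>0$,
\begin{equation}\label{p2}
|\la g,wf\ra|\le\delta\|w\|_{H^1}^2+C_\delta\|g\|_{\cC^{-\alpha}}^{3/2}\|w\|^2 .
\end{equation}
If $\|g\|_{\cC^{-\alpha}}\le1$, then for arbitrary $f,w,v,h$,
\begin{align}
|\la g,w^2f\ra|&\lesssim\|w\|_{L^4}^2\|f\|_{H^\beta}+\|w\|_{L^4}\|w\|_{H^{\beta+3/8}}\|f\|_{H^{3/8}},\label{p3}\\
|\la g,w^3\ra|&\lesssim\|w\|_{L^4}^2\|w\|_{H^\beta},\label{p4}\\
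|\la g,vh^2\ra|&\lesssim\|vh\|\|h\|_{H^\beta}+\|v\|_{H^{1+\sigma}}\|h\|\|h\|_{H^1}.\label{p5}
\end{align}

\pf Let $[f]_{b,p}=\|f\|_{L^p}+\sup_y|y|^{-b}\|f(\cdot+y)-f\|_{L^p}$. Besov duality and embedding give
$$|\la g,f\ra|\lesssim\|g\|_{\cC^{-a}}[f]_{b,1},\qquad [f]_{b,p}\lesssim\|f\|_{H^{b+3/2-3/p}}\quad(p\ge2).$$
We expand the increment of a product and apply H\"older's inequality. The exponents $(2,2)$ give (\ref{p1}). From now on take $(a,b)=(\alpha,\beta)$. Since $\beta+2\sigma\le2/3$, (\ref{p1}) and interpolation bound the left side of (\ref{p2}) by $C\|g\|_{\cC^{-\alpha}}\|w\|^{4/3}\|w\|_{H^1}^{2/3}$, and Young's inequality gives (\ref{p2}). The exponents $(4,4,2)$ and $(4,\frac83,\frac83)$ give (\ref{p3}), and $(4,4,2)$ alone gives (\ref{p4}). For (\ref{p5}), denote translation by $y$ with a tilde and write
$$\tilde v\tilde h^2-vh^2=(\tilde v\tilde h+vh)(\tilde h-h)+(\tilde v-v)\tilde hh .$$
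Use the exponents $(2,2)$ and $(3,3,3)$, together with $\beta+\frac12=1+\sigma$ and $\|h\|_{L^3}^2\lesssim\|h\|\|h\|_{H^1}$.\eop

We look for $w$ in
$$\cV=C([0,T];H)\cap L^\infty(0,T;H^\sigma)\cap L^2(0,T;H^{1+\sigma})\cap L^4([0,T]\times\T).$$
By interpolation, $\cV\subset L^{2/b}(0,T;H^b)$ for $0<b\le1$. Hence, by Lemma 2.2, the five terms of $\cN(w)$ belong to $L^p(0,T;H^{-1})$ with $1/p$ equal to
\begin{equation}\label{exps}
\tfrac12,\qquad\tfrac12,\qquad\tfrac34,\qquad\tfrac14+\tfrac12(\beta+\tfrac38),\qquad\tfrac23+\tfrac\beta2,
\end{equation}
respectively. All these numbers are less than $1$, and the norms are bounded on bounded sets of $(\mathbf d,w)$. The same estimates show that $f\mapsto\int_0^T\la\cN(w),f\ra dt$ is continuous on
\begin{equation}\label{test}
C([0,T];H)\cap L^2(0,T;H^1)\cap L^4([0,T]\times\T).
\end{equation}

\hd{Definition 2.3} Let $\mathbf d\in\cD$, $w_0\in H^\sigma$ and $n\le\infty$. A pair $(w,K)$ \emph{solves $S_n(\mathbf d,w_0)$} if the following conditions hold.

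(i) $w\in\cV$, $K\in C([0,T];E^*)$, $K_0=0$, and the total variation $|K|_T$ of $K$ in $E^*$ is finite.

(ii) $w_t=w_0+\int_0^t\cN(w)d\tau+\int_0^te^{\Theta}dK$ for all $t\le T$.

(iii) The path $X=\Phi+e^{-\Theta}w$ satisfies, for all $y\in C([0,T];E)$ and $t_0\le t_1$,
\begin{equation}\label{VI}
\int_{t_0}^{t_1}\la X-y,dK\ra+\int_{t_0}^{t_1}U_n(X)dt\le\int_{t_0}^{t_1}U_n(y)dt .
\end{equation}

\hd{Remark 2.4} For $n<\infty$, convexity shows that (\ref{VI}) holds when $dK=-DU_n(X)dt$. For $n=\infty$, (\ref{VI}) forces $X_t\in\Gamma$ for all $t$. In this case put $L_t=|K|_t$ and write $dK=-\mathbf n\,dL$ with $\|\mathbf n\|_{E^*}=1$. Taking for $y$ the points of a countable dense subset of $\Gamma$, we find that $\mathbf n_t\in N_\Gamma(X_t)$ for $dL$-a.e.\ $t$. In particular, $L$ increases only when $X\in\partial\Gamma$.

\section{Uniqueness and existence for the Skorohod problem}
For $0<\ell\le1$ define
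$$\Theta_\ell=e^{\ell^2\Delta}\Theta,\quad\omega_\ell=e^{-2\Theta_\ell},\quad F_\ell=\nabla(1-\Delta)^{-1}\partial_t\Theta_\ell,\quad G_\ell=|\nabla\Theta_\ell|^2+|F_\ell|^2 .$$
The following bounds are uniform in $t$, in $\ell$ and on bounded sets of data. The weight $\omega_\ell$ is bounded in $\cC^{1-\kappa}$ and bounded away from zero, and the smoothing estimates for the heat semigroup give
\begin{equation}\label{moll}
\|e^\Theta\omega_\ell-e^{-\Theta}\|_{L^\infty}\lesssim\ell^{1/2},\qquad\|\nabla(\Theta-\Theta_\ell)\|_{\cC^{-\sigma/2}}\lesssim\ell^{\sigma/4},\qquad\|G_\ell\|_{L^\infty}\lesssim\ell^{-2\kappa}.
\end{equation}

\hd{Lemma 3.1} There are $c,C>0$, depending only on a bound for $\|\mathbf d\|_\cD$, such that for all $t$, $\ell$ and $h\in H^{1+\sigma}$,
$$\tfrac12\la\partial_t\omega_\ell,h^2\ra+\la\Delta h-2\nabla\Theta\cdot\nabla h,\omega_\ell h\ra\le-c\|h\|_{H^1}^2+C\la1+G_\ell,h^2\ra+C\ell^{\sigma/4}\|h\|_{H^{1+\sigma}}^2 .$$

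\pf Integration by parts gives
$$\la\Delta h-2\nabla\Theta\cdot\nabla h,\omega_\ell h\ra=-\la\omega_\ell,|\nabla h|^2\ra-2\la\omega_\ell\nabla(\Theta-\Theta_\ell),h\nabla h\ra .$$
By (\ref{moll}) and (\ref{p1}) with $(a,b)=(\sigma/2,\sigma)$, the last term is at most $C\ell^{\sigma/4}\|h\|^2_{H^{1+\sigma}}$. Next, $\partial_t\Theta_\ell=q_\ell-\operatorname{div}F_\ell$, where $q_\ell=(1-\Delta)^{-1}\partial_t\Theta_\ell$ is uniformly bounded. Therefore
\begin{align*}
\tfrac12\la\partial_t\omega_\ell,h^2\ra&=\int\omega_\ell\big(-q_\ell h^2-2hF_\ell\cdot\nabla h+2h^2F_\ell\cdot\nabla\Theta_\ell\big)\\
&\le\tfrac12\la\omega_\ell,|\nabla h|^2\ra+C\la1+G_\ell,h^2\ra .
\end{align*}
Adding the two estimates proves the lemma.\eop

The last bound in (\ref{moll}) will suffice for existence. Uniqueness needs a better one.

\hd{Definition 3.2} A datum is \emph{logarithmic} if there are $\Lambda<\infty$, a sequence $\ell_j\downarrow0$ and constants $0\le\gamma_j\le\Lambda\log(1/\ell_j)$ such that
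$$\int_0^T\|G_{\ell_j}(t)-\gamma_j\|_{\cC^{-\alpha}}^{3/2}\,dt=o\big(\log(1/\ell_j)\big).$$

\hd{Theorem 3.3} If $\mathbf d$ is logarithmic, then $S_n(\mathbf d,w_0)$ has at most one solution, for every $n\le\infty$.

\pf Let $(w,K)$ and $(w',K')$ be solutions, and put $h=w-w'$, $v=w+w'$. The constants below may depend on both solutions, but not on $\ell$ or $t_0$. Suppose that $h_{t_0}=0$. For $t\ge t_0$,
\begin{equation}\label{chain}
\begin{split}
\tfrac12\la\omega_\ell(t),h_t^2\ra={}&\int_{t_0}^t\Big(\tfrac12\la\partial_\tau\omega_\ell,h^2\ra+\la\cN(w)-\cN(w'),\omega_\ell h\ra\Big)d\tau\\
&+\int_{t_0}^t\la e^\Theta\omega_\ell h,d(K-K')\ra .
\end{split}
\end{equation}
To see this, apply the chain rule to $e^{\eta\Delta}h$, which is continuous and of bounded variation in $H$. Then let $\eta\downarrow0$, noting that $e^{\eta\Delta}(\omega_\ell e^{\eta\Delta}h)\to\omega_\ell h$ in the space (\ref{test}).

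Add (\ref{VI}) for $X$ with $y=X'$ to (\ref{VI}) for $X'$ with $y=X$. This gives $\int_{t_0}^t\la e^{-\Theta}h,d(K-K')\ra\le0$. By (\ref{moll}), the last integral in (\ref{chain}) is thus at most
$$C\ell^{1/2}\sup_\tau\|h_\tau\|\,(|K|_T+|K'|_T)\le C\ell^{1/2}.$$

We turn to the first integral. Since $w^2+ww'+w'^2\ge\frac34v^2$, the cubic term contributes at most $-c\|vh\|^2$. By (\ref{p5}), (\ref{p2}) and Young's inequality, for every $\delta>0$ and every constant $\gamma\geq0$,
\begin{align*}
|\la\omega_\ell A,vh^2\ra|&\le\delta\|vh\|^2+\delta\|h\|_{H^1}^2+C_\delta(1+\|v\|_{H^{1+\sigma}}^2)\|h\|^2,\\
|\la\omega_\ell B,h^2\ra|&\le\delta\|h\|_{H^1}^2+C_\delta\|B\|_{\cC^{-\alpha}}^{3/2}\|h\|^2,\\
\la G_\ell,h^2\ra&\le\delta\|h\|_{H^1}^2+\big(\gamma+C_\delta\|G_\ell-\gamma\|_{\cC^{-\alpha}}^{3/2}\big)\|h\|^2 .
\end{align*}
Combine these with Lemma 3.1 and take $\delta$ small. With the integrable function $m=1+\|v\|_{H^{1+\sigma}}^2+\|B\|_{\cC^{-\alpha}}^{3/2}$ we obtain
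$$\|h_t\|^2\le C\ell^{\sigma/4}+C_1\int_{t_0}^t\big(\gamma+\|G_\ell-\gamma\|_{\cC^{-\alpha}}^{3/2}+m\big)\|h\|^2d\tau .$$
For $\ell=\ell_j$ and $\gamma=\gamma_j$, Gronwall's lemma gives
$$\|h_t\|^2\le C\,\ell_j^{\,\sigma/4-C_1\Lambda(t-t_0)-o(1)} .$$
Hence $h_t=0$ whenever $C_1\Lambda(t-t_0)<\sigma/4$. Starting from $t_0=0$, finitely many such steps cover $[0,T]$. Then $K=K'$ by Definition 2.3(ii).\eop

For smooth $\mathbf d$ and $w_0$ and finite $n$, consider the penalized equation
\begin{equation}\label{pen}
\partial_tw=\cN(w)+e^\Theta k,\qquad k=-DU_n(\Phi+e^{-\Theta}w).
\end{equation}
The map $w\mapsto k$ is bounded and Lipschitz from $H$ into a finite dimensional space of smooth functions. So (\ref{pen}) has a smooth local solution, which is global by the maximum principle. Together with $K_t=\int_0^tk\,d\tau$ it solves $S_n(\mathbf d,w_0)$.

\hd{Lemma 3.4} For every $\mathbf d_*\in\cD$ and $M>0$ there are an open neighbourhood $\mathcal O$ of $\mathbf d_*$ and a constant $C_*$ such that the solution of (\ref{pen}) satisfies
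\begin{equation}\label{apriori}
\|w\|_\cV+|K|_T\le C_*
\end{equation}
for all smooth $\mathbf d\in\mathcal O$, all smooth $w_0$ with $\|w_0\|_{H^\sigma}\le M$ and all finite $n$.

\pf Approximate $e^{-\Theta_*}(\Phi_*-x_0)$ in $C([0,T];\cC^{-\alpha})$ by a smooth function $\psi$. We can then choose a bounded neighbourhood $\mathcal O$ on which
\begin{equation}\label{psi}
\sup_t\|e^\Theta\psi-(\Phi-x_0)\|_E<\varrho .
\end{equation}
Constants below depend only on $\mathcal O,\psi,\varrho,M$ and $T$. Put $Q=\|w\|_{H^1}^2+\|w\|_{L^4}^4$, and introduce the finite numbers
$$M_1=1+\sup_t\|w\|^2+\int_0^T(Q+\|k\|_{E^*})dt,\qquad M_2=\sup_t\|w\|_{H^\sigma}^2+\int_0^T\|w\|_{H^{1+\sigma}}^2dt .$$

\emph{Step 1: $M_2\le CM_1^2$.} Test (\ref{pen}) with $f=(-\Delta)^\sigma w$. We have
$$\la g,f\ra=\iint(g(x)-g(y))(w(x)-w(y))J(x-y)\,dxdy,\qquad0\le J(z)\lesssim|z|^{-3-2\sigma}.$$
For $a=e^{-2\Theta}$, monotonicity of the cube gives
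\begin{align*}
\big((aw^3)(x)-(aw^3)(y)\big)(w(x)-w(y))&\ge(a(x)-a(y))\,w(y)^3(w(x)-w(y))\\
&\ge-C|x-y|^{1/2}(w(x)^4+w(y)^4).
\end{align*}
Thus $-\la aw^3,f\ra\le CQ$. For the other terms we use (\ref{p1}), (\ref{p2}), (\ref{p3}) and interpolation, noting that $\beta+\frac34+2\sigma\le\frac43$:
\begin{align*}
|\la\nabla\Theta\cdot\nabla w,f\ra|&\lesssim\|w\|_{H^{1+\sigma}}Q^{1/2},&|\la Bw,f\ra|&\lesssim Q+\|B\|_{\cC^{-\alpha}}^{3/2}\|w\|^2,\\
|\la Aw^2,f\ra|&\lesssim Q^{11/12}(1+\|w\|^{2/3}),&|\la e^\Theta k,f\ra|&\lesssim\|k\|_{E^*}\|w\| .
\end{align*}
The factor $\|w\|_{H^{1+\sigma}}$ is absorbed by the term coming from the Laplacian, at the cost of $CQ$. Integration in time proves the claim.

\emph{Step 2: $M_1\le C$.} Take $\ell=\ell_0M_1^{-8/\sigma}$, with a small constant $\ell_0$ to be fixed, and put
$$\mathcal J=\tfrac12\la\omega_\ell,w^2\ra+\la\psi,w\ra+C_0 .$$
We choose $C_0$ so that $\mathcal J$ is comparable to $1+\|w\|^2$. Then
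$$\mathcal J'=\tfrac12\la\partial_t\omega_\ell,w^2\ra+\la\cN(w),\omega_\ell w\ra+\la\partial_t\psi,w\ra+\la\cN(w),\psi\ra+\la e^\Theta(\omega_\ell w+\psi),k\ra .$$

Since $U_n$ vanishes on the ball of radius $4\varrho$ about $x_0$, we have $\la X-y,k\ra\le0$ for all $y$ in that ball. This means that $\la X-x_0,k\ra\le-4\varrho\|k\|_{E^*}$. By (\ref{psi}) and (\ref{moll}),
$$\la e^\Theta(\omega_\ell w+\psi),k\ra\le\big(-4\varrho+\varrho+C\ell^{1/2}M_1^{1/2}\big)\|k\|_{E^*}\le-2\varrho\|k\|_{E^*},$$
provided that $C\ell_0^{1/2}\le\varrho$. We fix such an $\ell_0\le1$.

By Lemma 3.1, (\ref{moll}), (\ref{p2}) and (\ref{p4}), the first two terms of $\mathcal J'$ add up to at most
$$-cQ+C\big(\ell^{-2\kappa}\|w\|^2+Q^{11/12}+\|B\|_{\cC^{-\alpha}}^{3/2}\|w\|^2+\ell^{\sigma/4}\|w\|_{H^{1+\sigma}}^2\big).$$
In the next two terms we split $\nabla\Theta=\nabla\Theta_\ell+\nabla(\Theta-\Theta_\ell)$. By (\ref{moll}), (\ref{p1}) and (\ref{p3}) they add up to at most
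$$C\big(1+Q^{3/4}+\ell^{-\kappa}Q^{1/2}+\ell^{\sigma/4}\|w\|_{H^{1+\sigma}}+\|B\|_{\cC^{-\alpha}}\|w\|^{1/3}Q^{1/3}\big).$$
Since $\|w\|^2\le Q^{1/2}$, Young's inequality yields
$$\mathcal J'+cQ+2\varrho\|k\|_{E^*}\le C\big(\ell^{-4\kappa}+\|B\|_{\cC^{-\alpha}}^{3/2}\mathcal J+\ell^{\sigma/4}\|w\|_{H^{1+\sigma}}^2\big).$$
By Gronwall's lemma, $M_1\le C(\ell^{-4\kappa}+\ell^{\sigma/4}M_2)$. Our choice of $\ell$ gives $\ell^{-4\kappa}\le CM_1^{1/2}$ and, by Step 1, $\ell^{\sigma/4}M_2\le C$. Hence $M_1\le C$, and then $M_2\le C$.\eop

\hd{Lemma 3.5} Assume that
\begin{equation}\label{conv}
\begin{gathered}
\mathbf d^j\to\mathbf d\ \text{ in }\cD,\qquad n_j\to n\ \text{ in }\mathbb N\cup\{\infty\},\qquad w_0^j\to w_0\ \text{ in }H,\\
\sup_j\Big(\|w_0^j\|_{H^\sigma}+U_{n_j}\big(\Phi^j_0+e^{-\Theta^j_0}w_0^j\big)\Big)<\infty .
\end{gathered}
\end{equation}
Let $(w^j,K^j)$ solve $S_{n_j}(\mathbf d^j,w_0^j)$ and satisfy (\ref{apriori}) uniformly in $j$. Then a subsequence converges in $C([0,T];H)^2$ to a solution of $S_n(\mathbf d,w_0)$.

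\pf We first show that the $K^j$ are equicontinuous in $H$. We omit the index $j$ and write $U=U_{n_j}$; all bounds are uniform in $j$.

The path $v_t=w_t-\int_0^te^\Theta dK$ is bounded in $H$. By (\ref{exps}) its derivative is bounded in $L^p(0,T;H^{-1})$ for some $p>1$. So these paths are equicontinuous in $H^{-1/2}$. It follows that the paths
$$f_t:=X_t-K_t=\Phi_t+e^{-\Theta_t}v_t+\int_0^t(e^{\Theta_\tau-\Theta_t}-1)\,dK_\tau$$
have a common modulus of continuity $\varpi$ in $E$. Also, (\ref{VI}) with $y=x_0$ gives $\int_0^TU(X)dt\le C$.

Fix $t_1$, and let $\eta$ be so small that $U(X_0)\le\eta^{-1/2}$. Let $t_0$ be the last time in $[0,t_1]$ at which $U(X)\le\eta^{-1/2}$. Then $t_1-t_0\le C\eta^{1/2}$. For $t\in[t_1,t_1+\eta]$, (\ref{VI}) with $y=X_{t_0}$ gives
\begin{align*}
\tfrac12\|K_t-K_{t_0}\|^2&=\int_{t_0}^t\la X_\tau-X_{t_0},dK_\tau\ra-\int_{t_0}^t\la f_\tau-f_{t_0},dK_\tau\ra\\
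&\le\int_{t_0}^t\big(U(X_{t_0})-U(X_\tau)\big)d\tau+C\varpi(\eta+C\eta^{1/2}).
\end{align*}
The last integrand is nonpositive on $[t_0,t_1]$, so its integral is at most $\eta^{1/2}$. Applying this bound at $t$ and at $t_1$ proves equicontinuity.

Now $K^j$ is bounded in $H^s$, while $w^j$ is bounded in $H^\sigma$ and equicontinuous in $H^{-1/2}$. Hence a subsequence converges in $C([0,T];H)^2$ to a pair $(w,K)$, which satisfies (\ref{apriori}) by lower semicontinuity. Since $K$ has one-sided limits in $E^*$ and is continuous in $H$, it is continuous in $E^*$.

By interpolation, $w^j\to w$ in $L^2(0,T;H^{1+\sigma/2})$, in $L^3(0,T;H^\beta)$ and in $L^3([0,T]\times\T)$. Together with (\ref{p1}), this lets us pass to the limit in each term of (\ref{N}), tested against a smooth function. Moreover, $\int\la g^j,dK^j\ra\to\int\la g,dK\ra$ whenever $g^j\to g$ in $C([0,T];E)$. Indeed, $g$ can be approximated uniformly by step functions, the variations are bounded, and $K^j_t\to K_t$ weakly in $E^*$. This proves (ii) of Definition 2.3, and also (iii) when $n<\infty$.

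If $n=\infty$, Fatou's lemma and (\ref{U}) give $X_t\in\Gamma$ for almost every $t$, hence for all $t$. It remains to check (\ref{VI}) for $y$ with values in $\Gamma$ on $[t_0,t_1]$. There $U_{n_j}(y)=0$ for large $j$, so $\int_{t_0}^{t_1}\la X^j-y,dK^j\ra\le0$, and this inequality passes to the limit.\eop

\hd{Theorem 3.6} (i) Let $\mathbf d\in\cD$, $w_0\in H^\sigma$ and $n\le\infty$, with $U_n(\Phi_0+e^{-\Theta_0}w_0)<\infty$. Then $S_n(\mathbf d,w_0)$ has a solution.

(ii) If (\ref{conv}) holds and $\mathbf d^j$, $\mathbf d$ are logarithmic, then the solutions of $S_{n_j}(\mathbf d^j,w_0^j)$ converge in $C([0,T];H)^2$ to the solution of $S_n(\mathbf d,w_0)$.

\pf (i) For $n<\infty$, approximate $\mathbf d$ and $w_0$ by smooth ones and apply Lemmas 3.4 and 3.5. For $n=\infty$, apply Lemma 3.5 again to the solutions just constructed, using (\ref{U}) for the initial point. In both cases the solution obtained satisfies (\ref{apriori}) whenever $\mathbf d\in\mathcal O$ and $\|w_0\|_{H^\sigma}\le M$.

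(ii) By Theorem 3.3 the solutions are those constructed in (i). They therefore satisfy (\ref{apriori}) uniformly for large $j$. Lemma 3.5 gives compactness, and Theorem 3.3 identifies every limit point.\eop

\section{The reflected $\Phi^4_3$ equation}
Let $W$ be a two-sided cylindrical Wiener process in $H$, and let $\mathcal L=\partial_t-\Delta+1$. Fix a radial $\chi\in C_c^\infty(\mathbb R^3)$ which equals $1$ near the origin. Let $W_\eps$ be obtained from $W$ by the Fourier multiplier $\chi(\eps k)$, $k\in\mathbb Z^3$. Define $Z_\eps,Y_\eps,\Psi_\eps$ as the stationary solutions of
$$\mathcal LZ_\eps=\sqrt2\,\dot W_\eps,\qquad\mathcal LY_\eps=V_\eps:=Z_\eps^2-a_\eps,\qquad\mathcal L\Psi_\eps=Z_\eps^3-3a_\eps Z_\eps,$$
where $a_\eps=\bE Z_\eps^2$. Put $b_\eps=\bE|\nabla Y_\eps|^2$ and $C_\eps=3a_\eps-9b_\eps$. The constant $b_\eps$ differs from the more usual $\bE[V_\eps Y_\eps]$ by the convergent quantity $\bE Y_\eps^2$. The regularized equation without reflection is
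\begin{equation}\label{free}
\mathcal L\Phi_\eps=-\Phi_\eps^3+C_\eps\Phi_\eps+\sqrt2\,\dot W_\eps,\qquad\Phi_\eps(0)=x'_\eps,
\end{equation}
where $x'_\eps$ is smooth and converges to some $x'$ in $\cC^{-\alpha}$. The limits provided by Theorem A.1 are written without the index $\eps$.

The regularized reflected equation is
\begin{equation}\label{reg}
dX_\eps=(\Delta X_\eps-X_\eps-X_\eps^3+C_\eps X_\eps)dt+dK_\eps+\sqrt2\,dW_\eps,\quad X_\eps(0)=x'_\eps+u_\eps\in\Gamma,
\end{equation}
with $u_\eps\in H^\sigma$. Here we require that $X_\eps-Z_\eps\in\cV$, that $K_\eps$ is as in Definition 2.3(i), and that (\ref{VI}) holds with $n=\infty$.

Put $\Theta^\eps=3Y_\eps$ and $w^\eps=e^{\Theta^\eps}(X_\eps-\Phi_\eps)$. Subtract (\ref{free}) from (\ref{reg}) and use the identity
$$e^\Theta(\partial_t-\Delta)(e^{-\Theta}w)=(\partial_t-\Delta)w+2\nabla\Theta\cdot\nabla w-\big((\partial_t-\Delta)\Theta+|\nabla\Theta|^2\big)w .$$
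This shows that (\ref{reg}) is equivalent to $S_\infty(\mathbf d^\eps,e^{\Theta^\eps(0)}u_\eps)$, where $\mathbf d^\eps=(\Phi_\eps,\Theta^\eps,B^\eps)$ and
$$B^\eps=-1-3Y_\eps+9(|\nabla Y_\eps|^2-b_\eps)-3(\Phi_\eps^2-Z_\eps^2).$$
Each $\mathbf d^\eps$ is logarithmic, since its $G_\ell$ is bounded uniformly in $\ell$.

With $R_\eps=\Phi_\eps-Z_\eps+\Psi_\eps$ we have
$$\Phi_\eps^2-Z_\eps^2=-2Z_\eps\Psi_\eps+2Z_\eps R_\eps+(R_\eps-\Psi_\eps)^2.$$
By Theorem A.1 and interpolation, $t^{3/5}Z_\eps R_\eps$ converges in $\cC^{-\alpha}$ and $t^{5/16}R_\eps$ converges in $L^\infty$, uniformly on $(0,T]$. Both $t^{-3/5}$ and $t^{-5/8}$ belong to $L^{3/2}(0,T)$. Since also $\partial_tY_\eps=(\Delta-1)Y_\eps+V_\eps$, we conclude that
\begin{equation}\label{data}
\mathbf d^\eps\to\mathbf d=(\Phi,\Theta,B)\quad\text{in $\cD$, in probability, where }\Theta=3Y .
\end{equation}

\subsection{The logarithmic bound}

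\hd{Theorem 4.1} Almost surely, the datum $\mathbf d$ is logarithmic.

\pf Let $\ell\le e^{-1}$ and $\lambda=\log(1/\ell)$. We have $F_\ell=3e^{\ell^2\Delta}\nabla((1-\Delta)^{-1}V-Y)$. So at a fixed time $G_\ell$ is a sum of six squares $f^2$, where each $f$ is a linear combination of $e^{\ell^2\Delta}\partial_iY$ and $e^{\ell^2\Delta}\partial_i(1-\Delta)^{-1}V$. We shall prove that
\begin{equation}\label{goal}
\bE f^2\lesssim\lambda,\qquad\bE\|f^2-\bE f^2\|_{\cC^{-1/2}}^{3/2}\lesssim\lambda^{3/4}.
\end{equation}

\emph{Step 1: the covariance.} Write $\la k\ra^2=1+4\pi^2|k|^2$. By Wick's theorem,
$$\bE|\hat V(k)|^2=2\sum_{k'}\la k'\ra^{-2}\la k-k'\ra^{-2}\lesssim\la k\ra^{-1}.$$
Minkowski's inequality gives $\bE|\hat Y(k)|^2\le\la k\ra^{-4}\bE|\hat V(k)|^2$. Hence the covariance $c(x-y)=\bE f(x)f(y)$ satisfies $0\le\hat c(k)\lesssim\la k\ra^{-3}e^{-\ell^2|k|^2}$. It follows that $c(0)\lesssim\lambda$ and, by the Hausdorff--Young inequality, that $\|c\|_{L^{12}}\lesssim1$.

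\emph{Step 2: the operator norm.} The variable $f(x)$ is a double Wiener integral. We regard its kernel as a symmetric operator $\mathcal A_x$ on $L^2(\mathbb R\times\T)$. Then $2\|\mathcal A_x\|_{HS}^2=c(0)\lesssim\lambda$. We claim that
\begin{equation}\label{op}
\|\mathcal A_x\|_{op}\lesssim1\quad\text{uniformly in $\ell$ and $x$.}
\end{equation}
Let $\zeta$ have norm one in $L^2(\mathbb R\times\T)$ and put $z=\sqrt2\,\mathcal L^{-1}\zeta$. The number $\la\mathcal A_x\zeta,\zeta\ra$ is obtained from the formula for $f(x)$ by replacing $V$ with $z^2$ and $Y$ with $\mathcal L^{-1}(z^2)$. On the Littlewood--Paley block $\Delta_j$, both $\nabla\mathcal L^{-1}$ and $\nabla(1-\Delta)^{-1}$ gain a factor $2^{-j}$ in the space-time supremum norm. Thus
$$|\la\mathcal A_x\zeta,\zeta\ra|\lesssim\sum_j2^{-j}\sup_t\|\Delta_j(z_t^2)\|_{L^\infty}.$$
Put $d_i=2^i\sup_t\|\Delta_iz_t\|$. The Cauchy--Schwarz inequality in time gives $d_i\lesssim\|\Delta_i\zeta\|_{L^2(\mathbb R\times\T)}$, so $\sum_id_i^2\lesssim1$. The kernel $\phi_j$ of $\Delta_j$ satisfies $\|\phi_j\|_{L^p}\lesssim2^{3j(1-1/p)}$. Splitting $z$ at frequency $2^j$ and using Bernstein's inequality, we get
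\begin{align*}
2^{-j}\|\Delta_j(z_t^2)\|_{L^\infty}&\lesssim2^{-j}\Big\|\sum_{i\le j}\Delta_iz_t\Big\|_{L^\infty}^2+2^{2j}\Big\|\sum_{i>j}\Delta_iz_t\Big\|^2\\
&\lesssim\Big(\sum_{i\le j}2^{(i-j)/2}d_i\Big)^2+\Big(\sum_{i>j}2^{j-i}d_i\Big)^2 .
\end{align*}
By Young's convolution inequality, the sum over $j$ is at most $C\sum_id_i^2$. This proves (\ref{op}).

\emph{Step 3: the fluctuations of $f^2$.} The covariance of $f(x)^2$ and $f(y)^2$ equals $2c(x-y)^2$ plus the joint cumulant of $f(x),f(x),f(y),f(y)$. This cumulant is a linear combination, with universal coefficients, of $\operatorname{tr}(\mathcal A_x^2\mathcal A_y^2)$ and $\operatorname{tr}(\mathcal A_x\mathcal A_y\mathcal A_x\mathcal A_y)$. Bound two factors in operator norm and two in Hilbert--Schmidt norm. By (\ref{op}), both traces are $O(\lambda)$. Therefore
$$\operatorname{Var}\big(\Delta_j(f^2)(x)\big)\lesssim\|\phi_j\|_{L^1}\|\phi_j\|_{L^{6/5}}\|c\|_{L^{12}}^2+\lambda\lesssim2^{j/2}\lambda .$$
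The field $f^2-\bE f^2$ lies in the chaoses of order at most four. By hypercontractivity, the $18$th moment of its $B^{-1/3}_{18,18}$-norm is $O(\lambda^9)$. This space embeds into $\cC^{-1/2}$, and (\ref{goal}) follows.

Finally, take $\ell_j=\exp(-j^8)$ and $\gamma_j=\bE G_{\ell_j}$, which is constant by stationarity. By (\ref{goal}), $\gamma_j\lesssim j^8$ and
$$\bE\sum_jj^{-8}\int_0^T\|G_{\ell_j}-\gamma_j\|_{\cC^{-\alpha}}^{3/2}dt\lesssim\sum_jj^{-2}<\infty .$$
So the terms of the random series tend to zero almost surely.\eop

\subsection{Strong solutions}
We use the state space $\mathcal S=\Gamma\cap(\cC^{-\alpha}+H^\sigma)$, which contains $\Gamma\cap\cC^{-\alpha}$.

\hd{Definition 4.2} Let $x=x'+u\in\mathcal S$ with $x'\in\cC^{-\alpha}$ and $u\in H^\sigma$, and let $\mathbf d$ be the datum (\ref{data}) with $\Phi(0)=x'$. A pair $(X,K)$ is a \emph{solution of (\ref{main})} if $(e^\Theta(X-\Phi),K)$ solves $S_\infty(\mathbf d,e^{\Theta(0)}u)$ on $[0,T]$ for every $T$. No adaptedness is required.

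\hd{Theorem 4.3} Assume Hypothesis 2.1 and let $x=x'+u\in\mathcal S$.

(i) Almost surely, (\ref{main}) has exactly one solution $(X,K)$. The path $X$ is continuous in $E$ and stays in $\mathcal S$. Moreover, $K_t=-\int_0^t\mathbf n\,dL$, where $L$ is continuous and nondecreasing, and
$$X_t\in\partial\Gamma,\qquad\mathbf n_t\in N_\Gamma(X_t),\qquad\|\mathbf n_t\|_{E^*}=1\qquad\text{for $dL$-a.e. }t .$$

(ii) Let $x'_\eps+u_\eps\in\Gamma$, where $x'_\eps$ is smooth and tends to $x'$ in $\cC^{-\alpha}$, and $u_\eps$ is bounded in $H^\sigma$ and tends to $u$ in $H$. Then (\ref{reg}) has a unique solution, and for every $T$
$$(X_\eps,K_\eps)\to(X,K)\quad\text{in }C([0,T];E\times H),\text{ in probability}.$$

(iii) $(X,K)$ does not depend on the decomposition of $x$. It is adapted to the completed filtration generated by $(W_t-W_0)_{t\ge0}$, and $X$ is a Markov process on $\mathcal S$.

\pf (i) This follows from Theorems 3.3, 3.6(i) and 4.1 and Remark 2.4. The solutions on different time intervals are consistent by uniqueness.

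(ii) Theorems 3.3 and 3.6(i) also apply to $\mathbf d^\eps$. By (\ref{data}), every sequence $\eps\to0$ has a subsequence along which $\mathbf d^\eps\to\mathbf d$ almost surely. Along it, Theorem 3.6(ii) gives almost sure convergence.

(iii) Approximations as in (ii) always exist. For example, take
$$x'_\eps=(1-\delta_\eps)e^{\eps\Delta}x'+\delta_\eps x_0,\qquad u_\eps=(1-\delta_\eps)u,$$
with $\delta_\eps\to0$ and $4\varrho\delta_\eps\ge\|e^{\eps\Delta}x'-x'\|_E$. Any other decomposition of $x$ has the form $(x'+g)+(u-g)$ with $g\in\cC^{-\alpha}\cap H^\sigma$. It is approximated by $(x'_\eps+e^{\eps\Delta}g)+(u_\eps-e^{\eps\Delta}g)$, which leads to the same equation (\ref{reg}). By (ii), the two solutions agree.

By Theorem 3.6(ii), $(X_\eps,K_\eps)$ is a limit of solutions of classical equations with smooth initial values, in which $dK$ is replaced by $-DU_n(X)dt$. These solutions are adapted to the stated filtration. Hence so are $(X_\eps,K_\eps)$ and $(X,K)$.

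By uniqueness, $X_\eps$ is Markov with respect to the filtration of the noise. Fix $t$. Almost surely along a subsequence, the decompositions
$$X_\eps(t)=\Phi_\eps(t)+e^{-\Theta^\eps(t)}w^\eps(t)$$
approximate $X(t)$ in the sense of (ii); the bound in $H^\sigma$ comes from (\ref{apriori}). By (ii), the law of the solution of (\ref{reg}) started at $X_\eps(t)$ then converges to the law of the solution of (\ref{main}) started at $X(t)$. So the Markov property passes to the limit.\eop

\subsection{The conditioned $\Phi^4_3$ measure}
Let $\mu$ be the $\Phi^4_3$ measure of Theorem A.2. It has full support in $\cC^{-\alpha}$, so $\mu(\Gamma)>0$.

\hd{Theorem 4.4} Assume Hypothesis 2.1. The process $X$ is reversible with respect to $\mu_\Gamma=\mu(\,\cdot\,|\,\Gamma)$. In particular, $\mu_\Gamma$ is invariant.

\pf Fix $T$ and a finite $n$, and write $U=U_n$. For $x\in\cC^{-\alpha}$ let $X^n=\Phi+e^{-\Theta}w$, where $\Phi(0)=x$ and $(w,K)$ solves $S_n(\mathbf d,0)$.

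\emph{Step 1: the law of $X^n$.} By Theorem 3.6(ii), $X^n$ is the limit of the solutions of (\ref{free}) with the additional drift $-DU$. This drift is bounded and contains finitely many Fourier modes. For small $\eps$ the multiplier $\chi(\eps k)$ leaves it unchanged, so Girsanov's theorem applies. Letting $\eps\to0$, we obtain for every bounded continuous $\mathcal F$ on $C([0,T];E)$
\begin{equation}\label{gir}
\bE\,\mathcal F(X^n)=\bE\Big[\mathcal F(\Phi)\exp\Big(-\tfrac12\mathcal M_T-\tfrac14\int_0^T\|DU(\Phi)\|^2dt\Big)\Big],
\end{equation}
where $\mathcal M_t=\sqrt2\int_0^t\la DU(\Phi),dW\ra$.

\emph{Step 2: identification of $\mathcal M$.} Let $\Phi(0)$ have law $\mu$ and be independent of $W$. Let $l$ be a trigonometric polynomial. By Theorem A.2 and truncation, $\la l,\cdot\ra$ and $U$ belong to the Dirichlet space of $\Phi$. We may use the stochastic calculus of [FOT11], which extends to quasi-regular forms by [MR92, Chapter VI].

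We claim that $\la l,\Phi-\sqrt2W\ra$ has zero quadratic variation on compact subintervals of $(0,T]$. Write $\Phi=Z-\Psi+R$. The process $\la l,Z-\sqrt2W\ra$ is $C^1$, and $\la l,R\ra$ is locally Lipschitz by Theorem A.1. At time lag $t$, the covariance of the $k$th Fourier mode of $\mathcal L\Psi_\eps$ is bounded by a constant times
$$\sum_{k_1+k_2+k_3=k}\ \prod_{i=1}^3\la k_i\ra^{-2}e^{-\la k_i\ra^2|t|}\lesssim|t|^{-1/4}.$$
Hence $\bE|\la l,\Psi_{t+\tau}-\Psi_t\ra|^2\lesssim\tau^{7/4}$ for $\tau\le1$, which proves the claim.

It follows that the martingale part in the Fukushima decomposition of $\la l,\Phi\ra$ is $\sqrt2\la l,W-W_0\ra$, because the difference of the two is a continuous martingale with zero quadratic variation. By the chain rule [FOT11, Section 5.6], the martingale part of $U(\Phi)$ is $\mathcal M$.

\emph{Step 3: time reversal.} Let $r_T$ denote time reversal of paths on $[0,T]$. The Lyons--Zheng decomposition [FOT11, Theorem 5.7.1] gives
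$$\mathcal M_T-\mathcal M_T\circ r_T=2\big(U(\Phi_T)-U(\Phi_0)\big).$$
Start $X^n$ from the probability measure $\mu_n$ proportional to $e^{-U_n}\mu$. By (\ref{gir}), its law has a density with respect to the stationary law of $\Phi$, proportional to
$$\exp\Big(-U(\Phi_0)-\tfrac12\mathcal M_T-\tfrac14\int_0^T\|DU(\Phi)\|^2dt\Big).$$
This density and the stationary law of $\Phi$ are both invariant under $r_T$. Hence so is the law of $X^n$.

By (\ref{U}), $\mu_n\to\mu_\Gamma$ in total variation. By Theorem 3.6(ii), $X^n\to X$ almost surely for each $x\in\Gamma\cap\cC^{-\alpha}$. Thus the law of $X$ started from $\mu_\Gamma$ is invariant under $r_T$ for every $T$.\eop

\hd{Remark 4.5} The following heuristic, which is not used above, explains the logarithm. The linearization of the regularized drift at $Z_\eps$ is $\Delta-1-3V_\eps-9b_\eps$. Second order perturbation theory puts the top of its spectrum near $9(\bE[V_\eps(1-\Delta)^{-1}V_\eps]-b_\eps)$. Up to a bounded term, the two constants are the same Fourier sum with different denominators, namely $\la k_1+k_2\ra^2$ and $\la k_1\ra^2+\la k_2\ra^2+\la k_1+k_2\ra^2$. Their difference is of order $\log(1/\eps)$. The counterterm of the parabolic problem is thus too small to renormalize the operator at a fixed time.

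\subsection{Examples}
(a) For $0\ne l\in H^s$ and $c\in\mathbb R$, the half-space $\{\la l,\cdot\ra\le c\}$ satisfies Hypothesis 2.1, with $\mathbf n=l/\|l\|_{H^s}$. So does the unit ball of $H^{-s}$, with $\mathbf n_t=(1-\Delta)^{-s}X_t$. These are the three dimensional counterparts of the sets in [RZZ15, Theorems 4.1.2 and 4.1.3].

\medskip\noindent
(b) Let $\rho\in H^s$ with $\int\rho>0$, and let
$$\Gamma=\{x\in E:(\rho*x)(z)\ge0\text{ for all }z\in\T\}.$$
The map $x\mapsto\rho*x$ is continuous from $E$ to $C(\T)$. So $\Gamma$ is a closed convex cone, and the constant function $1$ is an interior point. Theorems 4.3 and 4.4 give the stochastic quantization of the $\Phi^4_3$ field conditioned to have all its local averages nonnegative. Here $\Gamma$ is defined by a continuum of constraints, many of which may be active at once.

\section{Appendix}
We state the known results on the equation without reflection, in the notation of Section 4. Convergence is in probability as $\eps\to0$, for every $T$.

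\hd{Theorem A.1} (i) For every $\delta>0$, the fields
$$Z_\eps,\qquad V_\eps,\qquad Y_\eps,\qquad\Psi_\eps,\qquad Z_\eps\Psi_\eps,\qquad|\nabla Y_\eps|^2-b_\eps$$
converge in $C([0,T];\cC^{r-\delta})$, with $r=-\frac12,\,-1,\,1,\,\frac12,\,-\frac12,\,0$ respectively.

(ii) If smooth $x'_\eps$ converge to $x'$ in $\cC^{-\alpha}$, then $\Phi_\eps$ converges in $C([0,T];\cC^{-\alpha})$. For some $r>1/2$, the remainder $R_\eps=\Phi_\eps-Z_\eps+\Psi_\eps$ converges in the norm $\sup_{0<t\le T}t^{3/5}\|\cdot\|_{\cC^r}$. The limits do not depend on the sequence $x'_\eps$, and they depend continuously on $x'$. The derivative $\partial_tR$ is locally bounded on $(0,T]$ with values in $\cC^{-2}$.
\medskip

For the first five fields in (i) see [CC18], and for the last see [JP23]. Part (ii) is the local theory of [Ha14], [CC18] and [MW17, Section 2], combined with the global bound of [MW17]. Its last assertion is read off from the paracontrolled equation for $R$ in [MW17], whose right side is locally bounded in $\cC^{-1-\delta}$ for $t>0$.

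\hd{Theorem A.2} The limit $\Phi$ is a Markov process on $\cC^{-\alpha}$, reversible with respect to the $\Phi^4_3$ measure $\mu$. This measure has moments of all orders and full support. The Dirichlet form of $\Phi$ is quasi-regular. Its domain contains the functions $f(\la l_1,\cdot\ra,\dots,\la l_m,\cdot\ra)$ with $f\in C_b^\infty(\mathbb R^m)$ and trigonometric polynomials $l_i$, and on these it is given by $(u,v)\mapsto\int\la Du,Dv\ra d\mu$.
\medskip

Reversibility is obtained by lattice approximation in [HM18] and [ZZ18]; see also [GH21] for the tightness of the lattice measures at every coupling. The moment bounds are from [MW17], the support theorem is from [HSc22], and the statements on the Dirichlet form are from [ZZ18].

\end{document}
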